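\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\head}[1]{\begin{center}{\bf #1}\end{center}}
\begin{document}

\hfill Claude. Autonomous unpublished manuscript

\begin{center}{\bf\large On the XXZ Chain with a Domain Wall:\\
Scattering and Freezing when \boldmath$\Delta>1$}\end{center}

\begin{abstract}
We solve the scattering problem for the spin-$\frac12$ XXZ ferromagnet with
$\Delta>1$ in the sector containing a domain wall. As $t\to\infty$ every state
separates into a ground state of the wall and finitely many freely moving
droplets. In particular the wall has no excited bound states. For the sharp
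wall the droplets form a determinantal point process, and the distribution of
the final position of the wall is given by a Fredholm determinant. This
determines the frozen magnetization profile and the limit law of the
transferred magnetization.
\end{abstract}

\head{I. Introduction and Statement of Results}

A domain wall in the XXZ chain with $\Delta>1$ is seen numerically to stop
spreading \cite{GKSS,MPP}. This paper determines what it turns into, by
adapting the method of Tracy and Widom \cite{TW} for ASEP with step Bernoulli
initial condition. We diagonalize the Hamiltonian in the domain wall sector,
prove asymptotic completeness there, and find a Fredholm determinant for the
distribution of the frozen wall.

We begin with notation. Write $2\Delta=q+q^{-1}$ with $0<q<1$, and set
\[\tau=q^2,\qquad \kappa=q^{-1}-q,\qquad (a;\tau)_n=\prod_{j=0}^{n-1}(1-a\tau^j).\]
A configuration is a sequence $\eta\in\{0,1\}^{\Z}$ equal to 0 far to the left
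and to 1 far to the right. We call 1 a particle and 0 a hole. The
configurations are an orthonormal basis of a Hilbert space $\cH$. The operator
$h_s$ acts on sites $s,\,s+1$ by
\[h|00\ra=h|11\ra=0,\qquad h|01\ra=q|01\ra-|10\ra,\qquad
h|10\ra=q^{-1}|10\ra-|01\ra,\]
and the Hamiltonian is
\[H=\sum_s h_s=-\frac12\sum_s\Big(\sigma^1_s\sigma^1_{s+1}
+\sigma^2_s\sigma^2_{s+1}+\Delta\,(\sigma^3_s\sigma^3_{s+1}-1)\Big)
-\sqrt{\Delta^2-1}.\footnote{If $\cN$ counts the pairs of unequal neighbors,
then $\|H\chi\|\le C\|\cN\chi\|$ and $H$ changes $\cN$ by at most 2. So
configurations are analytic vectors, and $H$ is essentially self-adjoint on
their span. Inner products are linear in the second argument.}\]

Let $\cH_n$ be spanned by the configurations having $n$ more holes in $s\ge1$
than particles in $s\le0$. It is invariant under $H$, and the right shift $S$
maps it onto $\cH_{n+1}$. For such a configuration let $|\eta|$ be the least
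number of exchanges of neighbors that produce it from the step between $n$ and
$n+1$. These configurations correspond to partitions, with $|\eta|$ the size,
so
\[g_n=(\tau;\tau)_\infty^{1/2}\sum_{\eta\in\cH_n}q^{|\eta|}\,\eta\]
is a unit vector. It is annihilated by every $h_s$, and is the kink ground
state \cite{ASW,GW} at position $n$. The closed span of the $g_n$ is denoted by
$\cG$. For $n\ge0$ let $\psi_n$ be the normalized restriction of $g_n$ to
configurations with no particle in $s\le0$. Thus $\psi_0$ is the sharp wall
$|\cdots0011\cdots\ra$.

Droplets will be labeled by points of
\[\cC=\{z=q^me^{i\theta}:\ m\ge1\},\]
where $m=m(z)$ is the size of the droplet. Let $\mu$ be the measure on $\cC$
equal to $\tau^m\,d\theta/2\pi$ on the $m$th circle. Let $\cZ$ be the space of
finite subsets $Z\subset\cC$, with the finite measure $\nu$ equal to
$\mu^{\otimes r}/r!$ on $r$-point sets. Define
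\[E(z)=\kappa\,\frac{1-|z|^2}{|1-z|^2},\qquad
v(z)=-\frac{2\kappa\,{\rm Im}\,z}{|1-z|^2},\qquad E(Z)=\sum_{z\in Z}E(z),\]
\[L(z,z')=\frac1{1-z\bar z'},\qquad
K(z,z')=\frac1{1-z\bar z'}-\frac{\tau}{1-\tau z\bar z'},\]
and
\begin{equation}
d\PP_n(Z)=(\tau^{n+1};\tau)_\infty\,\det\big(L(z,z')\big)_{z,z'\in Z}\,
\prod_{z\in Z}|z|^{2n}\;d\nu(Z).\label{Pn}
\end{equation}
These are probability measures equivalent to $\nu$, and $\PP_0$ is the
determinantal process with kernel $K$ on $(\cC,\mu)$.

\medskip
\noindent{\bf Theorem 1}. There is a unitary map $\cU:\cH_0\to L^2(\cZ,\PP_0)$
which takes $\psi_0$ to 1 and $H$ to multiplication by $E(Z)$. Hence on each
$\cH_n$ zero is a simple eigenvalue of $H$ and the rest of the spectrum is
purely absolutely continuous.
\medskip

For the asymptotics we need the droplet wave functions. For $z=q^me^{i\theta}$
set
\[r_j=\frac{q^{m-j}-q^je^{i\theta}}{1-z}\quad(0\le j<m),\qquad\text{so that}
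\qquad 1-|r_j|^2=\frac{(1-\tau^j)(1-\tau^{m-j})}{|1-z|^2}.\]
Then $r_0=e^{ik}$, where $dk/d\theta=E(z)/\kappa$ and $dE/dk=v(z)$. For
$s=\{s_1<\cdots<s_m\}\subset\Z$ define
\[\varphi_z(s)=A(z)\,e^{iks_1}\prod_{j=1}^{m-1}r_j^{\,s_{j+1}-s_j-1},\qquad
\Phi f=\int f(z)\,\varphi_z\,d\mu(z).\]
By Parseval's identity in $s_1$ there is a smooth $A(z)>0$ which makes $\Phi$
an isometry on $L^2$ of the $m$th circle. We use this $A$.

Almost every $Z$ can be ordered so that
\[v(z_1)<\cdots<v(z_l)<0<v(z_{l+1})<\cdots<v(z_r).\]
The {\it type} of $Z$ consists of $l$ and the sizes $m_j=m(z_j)$. We set
\[M_-=m_1+\cdots+m_l,\qquad M_+=m_{l+1}+\cdots+m_r.\]
Given a type, consider tuples $(s^1,\ldots,s^r,\eta)$ where $s^j\subset\Z$ has
$m_j$ points. A tuple is {\it separated} if, reading from left to right, one
meets all of $s^1$, then all of $s^2$, and so on through $s^l$, then the first
particle and last hole of $\eta$ (in either order), and then
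$s^{l+1},\ldots,s^r$ in turn. Let $\cJ$ take a separated tuple to $\eta$ with
the spins in all the $s^j$ reversed, and take other tuples to zero. Different
separated tuples have different images, so $\cJ$ is a partial isometry. For $f$
supported on this type and $g\in\cG$ set
\[J(f\otimes g)=\cJ\big((\Phi\otimes\cdots\otimes\Phi)f\otimes g\big),\]
and extend linearly to $f$ supported on finitely many types.

\medskip
\noindent{\bf Theorem 2}. For all such $f$ and $g$ the limit
\[W(f\otimes g)=\lim_{t\to\infty}e^{itH}J(e^{-itE}f\otimes g)\]
exists, and $W$ extends to a unitary map of $L^2(\cZ,\nu)\otimes\cG$ {\it onto}
$\cH$. For every unit vector $\psi\in\cH$ and every operator $O$ acting on
finitely many sites,
\[\lim_{t\to\infty}\la e^{-itH}\psi,\,O\,e^{-itH}\psi\ra
={\rm tr}\,(\varrho_\psi\,O),\]
where $\varrho_\psi$ is the density matrix on $\cG$ obtained from $W^{-1}\psi$
by tracing out $L^2(\cZ,\nu)$.
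\medskip

For the states $\psi_n$ all this is explicit. Let $Q(t)$ be the number of
particles found in $s\le0$ at time $t$, which is the transferred magnetization.
For $j,k\ge1$ set
\[G_{jj}(\alpha)=\sum_{m\ge1}\tau^{jm}\cos m\alpha,\qquad
G_{jk}(\alpha)=\frac2{\pi(k-j)}\sum_{m\ge1}q^{(j+k)m}\sin m\alpha\quad
(j-k\ \text{odd}),\]
and let the other entries of $G(\alpha)$ be zero.

\medskip
\noindent{\bf Theorem 3}. For the initial state $\psi_n$ the set $Z$ of
outgoing droplets has distribution $\PP_n$, and the final position of the wall
is $X=n+M_--M_+$. Thus
\[\lim_{t\to\infty}\la e^{-itH}\psi_n,\,O\,e^{-itH}\psi_n\ra
=\sum_{j\in\Z}\PP_n(X=j)\,\la g_j,Og_j\ra,\]
where
\begin{equation}
\EE_n\,e^{i\alpha(X-n)}=(\tau^{n+1};\tau)_\infty\,
\det\big(I+G(\alpha)\big)_{j,k>n}.\label{char}
\end{equation}
Moreover $Q(t)$ converges in distribution to $M_-+Y$, where
\begin{equation}
\PP(Y=k\,|\,Z)=\frac{(\tau;\tau)_\infty\;\tau^{k(k+X)}}
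{(\tau;\tau)_k\,(\tau;\tau)_{k+X}},\qquad k\ge\max(0,-X).\label{Y}
\end{equation}
\medskip

In \cite{TW} a Bethe amplitude is summed over all configurations of a
half-line, each gap contributing a geometric series. An identity proved by
induction then collapses the sum over permutations, and the outcome is
recognized as a Fredholm determinant. We take the same three steps in
\S\S II--IV. The weight in our sum is a second Bethe amplitude. When its
parameters vanish it is $\psi_n$, which under the similarity between $H$ and the
ASEP generator weights all placements of $n$ holes equally, as a Bernoulli
measure does. The new point is that the resulting determinant identifies the
whole spectral measure of a cyclic vector. Completeness then follows in \S V
without propagation estimates for general states, and without constructing the
eigenfunctions of $H$.

For finitely many particles, Plancherel formulas go back to \cite{BT,BG}; see
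also \cite{BCPS}. The domain wall sector has infinitely many, and Saenz, Tracy
and Widom \cite{STW} remark that they do not know how to carry out the Bethe
Ansatz in it. Known results there include the ground states \cite{ASW,GW} and
the spectral gap \cite{KN}; droplet bands are studied in \cite{NSS}. The return
probability of $\psi_0$ was analyzed in \cite{MC,St}, in the latter through a
Fredholm determinant. Its limit reflects the component of $\psi_0$ along $g_0$,
whose weight $(\tau;\tau)_\infty$ tends to zero as $\Delta\to1$. We know of no
earlier proof of completeness in this sector, or determination of the frozen
profile. The identity in \S III is not new: it is a form of the
antisymmetrization relation of Cantini, Colomo and Pronko \cite{CCP}, and its
right side is Izergin's determinant \cite{Iz}. We include a proof in our
normalization. The process $\PP_0$ is a $q$-analogue of the Bergman kernel
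process of Peres and Vir\'ag \cite{PV}.

In the classical Landau--Lifshitz magnet a wall can oscillate forever. Gamayun,
Miao and Ilievski \cite{GMI} found such wobbling kinks and asked whether they
survive quantization. Theorems 1 and 2 show that for spin $\frac12$ they do
not. Also, the frozen profile is an average of translated kinks. For the sharp
wall, with $q=e^{-\gamma}$ and $\gamma\to0$,
\begin{equation}
{\rm Var}\,X\sim\Big(\frac{\pi^2}{48}+\frac{7\zeta(3)}{2\pi^2}\Big)\,
\gamma^{-2}.\label{var}
\end{equation}
So in the semiclassical regime of \cite{MPP} the standard deviation of the
displacement has the same order $\gamma^{-1}$ as the width of the kink.

\head{II. Preliminary Formula for the Bethe Vectors}

For $|w|\le1$ define
\[\xi(w)=\frac{q(1-w)}{1-\tau w},\qquad p(w)=\frac{1-\tau}{1-\tau w},\qquad
R_s(w)=I-\xi(w)\,h_s.\]
Then $|\xi(w)|\le1/\Delta$. Since $h_s$ is self-adjoint with eigenvalues 0 and
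$2\Delta$, the eigenvalues of $R_s(w)$ are 1 and $(w-\tau)/(1-\tau w)$. So
$R_s(w)$ is a contraction, and is unitary when $|w|=1$. Set
\[a(w)=\lim_{M\to-\infty,\ N\to\infty}R_N(w)\cdots R_{M+1}(w)R_M(w),\qquad
T(w)=S\,a(w).\]

The operator $T(w)$ is described by a carrier which enters empty from the left
and visits the sites in turn. Where the carrier and the site agree, nothing
happens. Where they differ, both stay as they are with amplitude $\xi(w)$, or an
empty carrier takes the particle with amplitude $p(w)$, or a full carrier drops
its particle with amplitude $w\,p(w)$. Beyond the last hole the carrier stays
empty for $d$ sites with amplitude $\xi(w)^d$. Hence the limit exists strongly,
$a(w)$ is a contraction commuting with $S$, and it is an isometry when $|w|=1$.
From the definition, for any configuration $\eta$,
\begin{equation}
a(1)=I,\qquad a(w)\eta=\eta-\xi(w)H\eta+O(\xi(w)^2),\qquad a(w)g_n=g_n.
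\label{a}
\end{equation}

These are six-vertex weights, and we use the following standard consequences of
the Yang--Baxter equation (see, e.g., \cite{Fa}). On a finite interval let
$B(w)$ be the operator for a carrier entering empty and leaving full, and $D(w)$
the one for a carrier entering and leaving full. Then the $B(w)$ commute with
each other, and
\begin{equation}
D(w)B(x)=F(w,x)\,B(x)D(w)+\Gamma(w,x)\,B(w)D(x),\label{DB}
\end{equation}
where
\[F(w,x)=\frac{w-\tau x}{q\,(w-x)}
=\frac{1+\xi(w)\xi(x)-2\Delta\,\xi(w)}{\xi(x)-\xi(w)},\qquad
\Gamma(w,x)=\frac{(1-\tau)\,w}{q\,(x-w)}.\]
Since $T(w)$ is a strong limit of operators $B(w)$, the $a(w)$ commute.

For $x=(x_1,\ldots,x_n)$ let
\[\Psi(x)=T(x_1)\cdots T(x_n)\,\psi_0.\]
The left half-line stays empty, so this is $B(x_1)\cdots B(x_n)$ applied to the
full half-line $\Z^+$. It has $n$ holes there, and we write $\Psi(x;s)$ for the
amplitude of holes at $s_1<\cdots<s_n$. This is a rational function of $x$
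involving only the interval $[1,s_n]$. Denote by $x^k$ the tuple with $x_k$
omitted. As $D(w)$ fixes the full half-line, (\ref{DB}) gives the usual formula
of the algebraic Bethe Ansatz,
\begin{equation}
D(w)\Psi(x)=\prod_iF(w,x_i)\,\Psi(x)
+\sum_k\Gamma(w,x_k)\prod_{i\ne k}F(x_k,x_i)\;B(w)\Psi(x^k).\label{DPsi}
\end{equation}

Now split off site 1, and let $\Psi'$ be the vector $\Psi$ built on the sites
$s\ge2$. We claim that
\begin{equation}
\Psi(x)=\prod_i\xi(x_i)\;|1\ra\otimes\Psi'(x)
+\sum_kc_k(x)\;|0\ra\otimes\Psi'(x^k),\label{rec}
\end{equation}
where
\[c_k(x)=p(x_k)\prod_{i\ne k}F(x_k,x_i)\,\xi(x_i).\]
Let the carriers pass in the order $1,\ldots,n$. The first term is the case in
which none takes the particle at site 1. If carrier $l$ takes it, the amplitude
at site 1 is $p(x_l)\prod_{i<l}\xi(x_i)$, and this carrier acts on the remaining
sites by $D(x_l)$. By (\ref{DPsi}) the coefficient of $\Psi'(x^k)$ is therefore
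\[p(x_k)\prod_{i<k}F(x_k,x_i)\xi(x_i)
+\sum_{l>k}p(x_l)\,\xi(x_k)\,\Gamma(x_l,x_k)
\prod_{i<l,\ i\ne k}F(x_k,x_i)\xi(x_i).\]
This telescopes to $c_k(x)$, because
\[p(x_l)\,\xi(x_k)\,\Gamma(x_l,x_k)=p(x_k)\,\big(F(x_k,x_l)\,\xi(x_l)-1\big).\]
Iterating (\ref{rec}) gives
\begin{equation}
\Psi(x;s)=\prod_ip(x_i)\sum_{\sigma\in\mathbb S_n}\ \prod_{i<j}
F(x_{\sigma(i)},x_{\sigma(j)})\ \prod_i\xi(x_{\sigma(i)})^{s_i-1}.\label{Psi}
\end{equation}

When all $x_i=0$ no carrier drops a particle, so the holes are created one at a
time and never move. An order of creation with $d$ inversions contributes
$(1-\tau)^n\tau^d\,q^{\sum(s_i-i)}$. Summing over the orders,
\begin{equation}
\Psi(0;s)=(\tau;\tau)_n\,q^{\sum(s_i-i)}.\label{zero}
\end{equation}
In particular $\psi_n$ is a multiple of $S^na(0)^n\psi_0$.

We also need that the vectors $a(x_1)\cdots a(x_n)\psi_0$ with $n\ge0$ and
$|x_i|\le1$ span a dense subspace of $\cH_0$. By (\ref{Psi}),
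$\Psi(x)/\prod p(x_i)$ is an $\ell^2$-valued analytic function of the
$\xi_i=\xi(x_i)$ in the unit polydisc. Its entry at $s$ is a polynomial whose
homogeneous part of lowest degree is the Schur polynomial
\[\det\big(\xi_j^{s_i-1}\big)\Big/\prod_{i<j}(\xi_j-\xi_i),\]
of degree $\sum(s_i-i)$. Suppose a nonzero vector $\chi$, with $n$ holes in
$\Z^+$ and nothing in $s\le0$, were orthogonal to all $\Psi(x)$. The terms of
lowest degree in $\sum_s\overline{\chi(s)}\,\Psi(x;s)=0$ would give a nontrivial
linear relation among finitely many Schur polynomials, which is impossible. So
the closed span of the $\Psi(x)$ contains every configuration of this kind. Any
configuration in $\cH_0$ becomes one after $S^n$ is applied with $n$ large, and
the assertion follows.

\head{III. A Combinatorial Identity}

We now sum over all positions of the holes. The result, for $x$ and $y$ in the
closed unit polydisc, is
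\begin{equation}
\la\Psi(y),\Psi(x)\ra=\frac{\det\big(K(x_i,y_j)\big)}{\det\big(L(x_i,y_j)\big)},
\label{iden}
\end{equation}
where the apparent singularities on the right are removable. Call the left side
$I_n$ and the right side $I_n^*$, and regard both as functions of the $x_i$ and
$\bar y_j$. We use induction, starting with $I_0=I_0^*=1$.

Put
\[\Theta=\prod_{i,j}(1-\tau x_i\bar y_j),\qquad
\Lambda=\Big(1-\prod_i\xi(x_i)\overline{\xi(y_i)}\Big)
\prod_i(1-\tau x_i)(1-\tau\bar y_i).\]
Here $\Lambda$ is a polynomial of degree at most one in each variable. We have
$K(x,y)=(1-\tau)/\big((1-x\bar y)(1-\tau x\bar y)\big)$, and Cauchy's formula is
\begin{equation}
\det\big(L(x_i,y_j)\big)=\frac{\prod_{i<j}(x_j-x_i)(\bar y_j-\bar y_i)}
{\prod_{i,j}(1-x_i\bar y_j)}.\label{cauchy}
\end{equation}
It follows that $\Theta I_n^*$ is a polynomial of degree at most $n-1$ in each
variable.

Taking inner products in (\ref{rec}), which amounts to summing the geometric
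series over the first gap, gives
\[\Big(1-\prod_i\xi(x_i)\overline{\xi(y_i)}\Big)\,I_n(x,y)
=\sum_{k,l}c_k(x)\,\overline{c_l(y)}\;I_{n-1}(x^k,y^l).\]
On the right we may replace $I_{n-1}$ by $I^*_{n-1}$. Observe that
\[c_k(x)\prod_i(1-\tau x_i)
=(1-\tau)\prod_{i\ne k}\frac{(1-x_i)(x_k-\tau x_i)}{x_k-x_i}.\]
So $\Lambda\Theta I_n$ is a rational function whose only possible poles are
simple ones at $x_i=x_k$ and $\bar y_j=\bar y_l$. These are absent since the
function is symmetric in $x$ and in $\bar y$. The $(k,l)$ term grows at most like
the $n$th power of $x_k$, and like the power $1+(n-2)+1=n$ of any other $x_i$.
The same holds for $\bar y$. Hence $\Lambda\Theta\,(I_n-I_n^*)$ is a polynomial
of degree at most $n$ in each variable.

Suppose $x_i=y_j$ lies on the unit circle. Then $T(x_i)$ is an isometry, and so
$I_n(x,y)=I_{n-1}(x^i,y^j)$. The same reduction holds for $I^*_n$, since as
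$x_i\bar y_j\to1$ each determinant is dominated by its $(i,j)$ entry and the
ratio of these entries tends to 1. The polynomial is therefore divisible by
every $1-x_i\bar y_j$, and by the bound on its degree
\[\Lambda\Theta\,(I_n-I_n^*)=c\,\prod_{i,j}(1-x_i\bar y_j)\]
for a constant $c$.

To find $c$ take all $x_i=1$ and all $y_j=0$, where $\Lambda\Theta\ne0$. Then
$\Psi(x)=S^n\psi_0$, and $I_n=(\tau;\tau)_n$ by (\ref{zero}). On the other hand
\begin{equation}
L(x,y)=\sum_{k\ge0}(x\bar y)^k,\qquad
K(x,y)=\sum_{k\ge0}(1-\tau^{k+1})(x\bar y)^k.\label{series}
\end{equation}
Expand both determinants in $I_n^*$ by the Cauchy--Binet formula. As $y\to0$ the
set of exponents $\{0,\ldots,n-1\}$ dominates, which gives
$I_n^*=(\tau;\tau)_n$. Thus $c=0$, and (\ref{iden}) is proved.

\head{IV. Fredholm Determinant Representation}

The functions $z^k$, $k\ge0$, are orthogonal in $L^2(\mu)$, with squared norms
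\[\mu_k=\sum_{m\ge1}\tau^{m(k+1)}=\frac{\tau^{k+1}}{1-\tau^{k+1}}.\]
So the kernel $L$ defines a positive trace class operator with nonzero
eigenvalues $\mu_k$, and
\[\int\det\big(L(z,z')\big)_{z,z'\in Z}\,d\nu(Z)=\det(I+L)=\prod_k(1+\mu_k)
=\frac1{(\tau;\tau)_\infty}.\]
Replacing $\mu$ by $|z|^{2n}\mu$ replaces $\mu_k$ by $\mu_{k+n}$. Hence the
measures (\ref{Pn}) have mass one. Their densities are positive by
(\ref{cauchy}).

For $|x_i|,|y_j|<1$ let $\mathcal D(x,y;Z)$ be the determinant of $L$ with rows
indexed by $x_1,\ldots,x_n$ followed by $Z$, and columns by $y_1,\ldots,y_n$
followed by $Z$. We expand it by Cauchy--Binet, separate the $x$ and $y$ from
the $z$ by Laplace expansions, and integrate using orthogonality. This gives
\[\int\mathcal D(x,y;Z)\,d\nu(Z)=\sum_{k_1<\cdots<k_n}\det\big(x_i^{k_j}\big)\,
\det\big(\bar y_i^{k_j}\big)\prod_{k\notin\{k_1,\ldots,k_n\}}(1+\mu_k).\]
Since $(1+\mu_k)^{-1}=1-\tau^{k+1}$, we obtain from (\ref{series}) the Fredholm
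minor
\begin{equation}
\int\mathcal D(x,y;Z)\,d\nu(Z)=\det(I+L)\,\det\big(K(x_i,y_j)\big).\label{minor}
\end{equation}
With $y=x$ in $\cC^n$ this says that $\PP_0$ has correlation kernel $K$.

Next define
\[a_z(w)=\frac{w-z}{1-\bar zw}\cdot\frac{1-\bar z}{1-z},\qquad
a_Z(w)=\prod_{z\in Z}a_z(w).\]
Thus $a_Z$ is the finite Blaschke product with zero set $Z$ and $a_Z(1)=1$. By
(\ref{cauchy}),
\[\mathcal D(x,y;Z)=\det\big(L(x_i,y_j)\big)\,
\det\big(L(z,z')\big)_{z,z'\in Z}\,\prod_ia_Z(x_i)\,\overline{a_Z(y_i)}.\]
Combining this with (\ref{iden}) and (\ref{minor}), we find that
\begin{equation}
\big\la a(y_1)\cdots a(y_n)\psi_0,\ a(x_1)\cdots a(x_n)\psi_0\big\ra
=\EE_0\prod_ia_Z(x_i)\,\overline{a_Z(y_i)}.\label{mom}
\end{equation}
By continuity this holds on the closed polydisc. Since $a(1)=I$ and $a_Z(1)=1$,
it also holds when the numbers of $x$'s and $y$'s differ. By the density proved
in \S II there is then an isometry $\cU:\cH_0\to L^2(\cZ,\PP_0)$ such that
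\begin{equation}
\cU\psi_0=1,\qquad \cU\,a(w)=a_Z(w)\,\cU\qquad(|w|\le1).\label{U}
\end{equation}

As $w\to1$ we have $(1-a_Z(w))/\xi(w)\to E(Z)$ for every $Z$. So (\ref{a}) and
(\ref{U}) give $\cU H\eta=E\,\cU\eta$ for each configuration $\eta$ in $\cH_0$.
These span a core, and therefore
\begin{equation}
\cU\,e^{itH}=e^{itE}\,\cU.\label{UH}
\end{equation}
In particular $a(w)$ commutes with $e^{itH}$ on $\cH_0$, and by translation on
all of $\cH$.

On $r$-point sets with $r\ge1$ and given sizes, $E(Z)$ is a positive nonconstant
real-analytic function of the angles. It therefore takes sets of positive
measure to sets of positive measure, and multiplication by it has purely
absolutely continuous spectrum. The set $Z=\emptyset$ gives the simple
eigenvalue zero. So Theorem 1 will follow once we know that $\cU$ is onto, which
is shown in the next section.

\head{V. Asymptotics as \boldmath$t\to\infty$}

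We first consider one droplet. The operators $H$ and $a(w)$ are defined as
before on the space of $m$ holes in a full line, and on the space of $m$
particles in an empty line. The carrier now enters and leaves in the state of
the background, so it takes and drops particles equally often. Hence reversing
all spins identifies the two versions of $a(w)$, and likewise those of $H$. We
show that
\begin{equation}
a(w)\,\Phi f=\Phi\big(a_z(w)f\big),\qquad H\,\Phi f=\Phi(Ef).\label{drop}
\end{equation}

Take holes in a full line. Let $z$ be nonreal, of size $m$, and choose
\[x_i=\tau^{i-1}/\bar z\qquad(i=1,\ldots,m).\]
Then $F(x_{i+1},x_i)=0$, so only the identity permutation contributes to
(\ref{Psi}). Also $\prod_{i>j}\xi(x_i)=r_j$. Hence $\Psi(x;s)$ is a nonzero
multiple of $\varphi_z(s)$ for $s_1\ge1$. In (\ref{DPsi}), which is an identity
of rational functions in each coordinate, take $w$ different from the $x_i$.
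Only the term $k=1$ of the sum survives, and
\[\prod_iF(w,x_i)=q^{-m}\,\frac{w-z}{w-1/\bar z}=e^{-ik}\,a_z(w),\]
where $e^{ik}=r_0$ in this display.

Translate $s$ far to the right, keeping its gaps fixed. The vector $\Psi(x^1)$
is bounded, since it is built from $r_1,\ldots,r_{m-1}$. The carrier of $B(w)$
must stay empty before $s_1$. So the entry of $B(w)\Psi(x^1)$ at $s$ is
$O(|\xi(w)|^{s_1})$, and tends to zero. In the sum over initial holes $s'$ that
defines $D(w)\varphi_z(s)$, only $s_1'$ has an infinite range, and its weight
decays geometrically. So in the limit we get
$Sa(w)\varphi_z=e^{-ik}a_z(w)\varphi_z$ on the whole line. Since
$S\varphi_z=e^{-ik}\varphi_z$, this gives $a(w)\varphi_z=a_z(w)\varphi_z$. The
excluded values of $z$ and $w$ follow by continuity. Integrating gives the first
part of (\ref{drop}), and differentiating at $w=1$ gives the second.

Next we construct $W$ by Cook's method. Fix a type and take
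$f=f_1\otimes\cdots\otimes f_r$, where $f_j$ is smooth and $v$ maps its support
into a compact interval $V_j$, with
\[V_1<\cdots<V_l<0<V_{l+1}<\cdots<V_r.\]
Such products span a dense subspace of the functions of this type. Since $J$ is
a contraction on each type, it suffices to consider them and $g=g_n$. Put
\[\chi(t)=\Phi(e^{-itE}f_1)\otimes\cdots\otimes\Phi(e^{-itE}f_r)\otimes g_n.\]
By (\ref{drop}), $i\,d\chi/dt=H'\chi$, where $H'$ is the sum of the Hamiltonians
of the $r+1$ factors.

The integral for the $j$th factor has phase $ks_1-tE$, whose derivative in $k$
is $s_1-tv$. Its amplitude, and each derivative of the amplitude, is
$O(\vartheta^{s_m-s_1})$ for some $\vartheta<1$. So the factor is always
$O(\vartheta^{s_m-s_1})$. If $\delta>0$ and ${\rm dist}(s_1,tV_j)\ge\delta t$,
integration by parts improves this to
\[O\big({\rm dist}(s_1,tV_j)^{-N}\,\vartheta^{s_m-s_1}\big)\]
for every $N$. Truncate the $j$th factor to sets of diameter at most $\sqrt t$
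with ${\rm dist}(s_1,tV_j)<\delta t$, and truncate $g_n$ to $|\eta|\le\sqrt t$.
The resulting product vector $\tilde\chi(t)$ satisfies
\begin{equation}
\|\cN(\chi(t)-\tilde\chi(t))\|=O(t^{-N})\quad\text{for every }N,\label{trunc}
\end{equation}
where $\cN\ge1$ acts on the last factor.

For small $\delta$ and large $t$, every tuple in $\tilde\chi(t)$ is separated,
with distances of order $t$ between its pieces. On such tuples $H\cJ=\cJ H'$. On
any vector $H\cJ-\cJ H'$ is bounded by a constant times $\cN$. Hence the
derivative of $e^{itH}\cJ\chi(t)$ is $O(t^{-N})$, and the limit defining $W$
exists.

For two vectors of the same type, inner products are preserved in the limit,
since $\cJ$ is isometric on separated tuples. For large $t$ the type can be read
off from any configuration occurring in $\cJ\tilde\chi(t)$, by grouping the
reversed spins far from the origin into clusters. So different types have
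orthogonal images. Thus $W$ extends to an isometry of
$L^2(\cZ,\nu)\otimes\cG$ into $\cH$. Because $S$ commutes with $H$ and
translates every piece,
\begin{equation}
S\,W(f\otimes g_n)=W\big(e^{-i\sum_zk(z)}f\otimes g_{n+1}\big).\label{shift}
\end{equation}

We now show that
\begin{equation}
a(w)\,W(f\otimes g_n)=W\big(a_Z(w)f\otimes g_n\big)\qquad(|w|=1).\label{inter}
\end{equation}
Divide $\Z$ into $r+1$ consecutive intervals, each containing one piece of
$\tilde\chi(t)$ at distance at least $d=\delta't$ from its ends, where
$\delta'>0$. Then $\cJ\tilde\chi(t)$ is a tensor product over the intervals.
Apply the factors $R_s(w)$ of $a(w)$ from left to right.

After the factors inside the first interval have acted, the part of the state in
which its last site differs from the background has norm $O(\Delta^{-d})$. On
the remaining part, the factor joining the first two intervals sees two equal
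spins and acts as the identity. Continue in this way through all the intervals.
With error $O(\Delta^{-d})$, the effect of $a(w)$ is to apply $a(w)$ to each
piece separately. By (\ref{a}), (\ref{drop}) and (\ref{trunc}),
\[a(w)\,J(e^{-itE}f\otimes g_n)=J\big(e^{-itE}a_Z(w)f\otimes g_n\big)+o(1).\]
Since $a(w)$ commutes with $e^{itH}$, this proves (\ref{inter}).

We can now prove completeness. The vector $W(f\otimes g_n)$ lies in $\cH_0$ when
$n=M_--M_+$, and this number is constant on each type. Choosing $n$ in this way
on every type gives an isometry $W_0:L^2(\cZ,\nu)\to\cH_0$. By (\ref{U}) and
(\ref{inter}), the isometry
\[\cU W_0:L^2(\cZ,\nu)\to L^2(\cZ,\PP_0)\]
commutes with multiplication by $a_Z(w)$ for $|w|=1$. These functions have
modulus one, so it commutes with their conjugates also. Countably many of them
separate the points of $\cZ$, because a finite Blaschke product is determined by
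its boundary values. Hence $\cU W_0$ commutes with multiplication by every
bounded Borel function.

It follows that $\cU W_0$ is multiplication by the function $u=\cU W_01$, and
since it is isometric, $|u|^2\,d\PP_0=d\nu$. As $\PP_0$ and $\nu$ are
equivalent, $\cU W_0$ is onto. Therefore $\cU$ is onto, which finishes the proof
of Theorem 1. Since $\cU$ is injective, $W_0$ is onto as well. By (\ref{shift})
the range of $W$ then contains every $\cH_n$, so $W$ is unitary.

Let $O$ act on finitely many sites. For large $t$ these sites are far from all
the droplets in $\tilde\chi(t)$. So $O\cJ\chi(t)$ differs by $o(1)$ from the
vector obtained when $g_n$ is replaced by $Og_n$. Arguing as for the isometry of
$W$, we get
\begin{equation}
\lim_{t\to\infty}\big\la e^{-itH}W(f'\otimes g_{n'}),\
O\,e^{-itH}W(f\otimes g_n)\big\ra=\la f',f\ra\,\la g_{n'},Og_n\ra.\label{local}
\end{equation}
The vectors $W(f\otimes g_n)$ span a dense subspace of $\cH$ and $O$ is bounded.
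This gives the last assertion of Theorem 2.

For Theorem 3, note that (\ref{U}) gives
\[W_0^{-1}\,a(0)^n\psi_0=a_Z(0)^n/u,\qquad |a_Z(0)|=\prod_{z\in Z}|z|.\]
Recall that $\psi_n$ is a multiple of $S^na(0)^n\psi_0$. By (\ref{shift}),
$W^{-1}\psi_n$ is therefore a function $Z\mapsto f(Z)\,g_{X(Z)}$, with
$X=n+M_--M_+$ and $|f|^2d\nu=d\PP_n$. This gives the distribution of the droplets
and, by Theorem 2, the limit of local observables.

Set $\phi(z)=\exp\big(i\alpha\,m(z)\,{\rm sgn\,Im}\,z\big)$. The droplets moving
to the left are those with ${\rm Im}\,z>0$, so
$e^{i\alpha(X-n)}=\prod_{z\in Z}\phi(z)$. By (\ref{Pn}), its expectation is
$(\tau^{n+1};\tau)_\infty$ times the Fredholm determinant of
$I+\phi\,|z|^{2n}L$ on $L^2(\mu)$. By (\ref{series}) this determinant equals
\[\det\Big(\delta_{jk}+\int\phi(z)\,|z|^{2n}z^j\bar z^k\,d\mu\Big)_{j,k\ge0}.\]
The integral is $G_{j+n+1,\,k+n+1}(\alpha)$, and (\ref{char}) follows.

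Let $Q$ be the operator counting particles in $s\le0$. On $\cJ\tilde\chi(t)$ it
acts as $M_-$ plus the count for the last factor. So (\ref{local}) holds with
$O=e^{i\alpha Q}$ if $f$ is multiplied by $e^{i\alpha M_-}$ on the right side.
Hence $Q(t)$ converges in distribution to $M_-+Y$, where $Y$ is the count in the
state $g_X$. A configuration in $\cH_X$ with $k$ particles in $s\le0$ has $k+X$
holes in $s\ge1$. The least value of $|\eta|$ among these is $k(k+X)$. Moving the
particles further left and the holes further right contributes the generating
functions $1/(\tau;\tau)_k$ and $1/(\tau;\tau)_{k+X}$. This is (\ref{Y}), and
Theorem 3 is proved.

Finally we derive (\ref{var}). For $n=0$, $X$ is the linear statistic of
$b(z)=m(z)\,{\rm sgn\,Im}\,z$ in the determinantal process $\PP_0$. Its variance
is
\[\int b^2K(z,z)\,d\mu-\iint b(z)\,b(z')\,|K(z,z')|^2\,d\mu\,d\mu,\]
which by (\ref{series}) equals
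\[\sum_{j\ge1}\frac{\tau^j(1+\tau^j)}{(1-\tau^j)^2}
-\frac4{\pi^2}\sum_{\substack{j,k\ge1\\ j-k\ \rm odd}}
\frac{(1-\tau^j)(1-\tau^k)\,\tau^{j+k}}{(j-k)^2\,(1-q^{j+k})^4}.\]
After multiplication by $\gamma^2$ each term is bounded by its limit as
$\gamma\to0$. So $\gamma^2\,{\rm Var}\,X$ tends to
\[\frac{\pi^2}{12}-\frac{16}{\pi^2}\sum_{j-k\ \rm odd}
\frac{jk}{(j-k)^2(j+k)^4}.\]
Taking the odd numbers $j+k$ and $|j-k|$ as summation variables shows that the
last sum is $\frac14\big(\pi^4/64-7\zeta(3)/8\big)$, and this gives (\ref{var}).

\end{document}
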